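\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,sectsty,hyperref}
\hypersetup{hidelinks}
\sectionfont{\scshape\centering\fontsize{12}{14}\selectfont}
\subsectionfont{\scshape\fontsize{12}{14}\selectfont}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\fr}{\mathfrak}

\title{\large\bf Obstructions to overconvergence in rigid analytic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study when a smooth rigid analytic variety is the completion of a dagger analytic variety. We construct a smooth quasi-projective variety over $\Fp$ which lifts formally to $\bZ_p$, although none of its lifts, over any complete extension of $\bQ_p$, has a dagger structure. This follows from a universality theorem: every finite system of functional equations is the lifting problem of a smooth variety, and overconvergent lifts exist exactly when overconvergent solutions do. In particular the existence of an overconvergent lift is undecidable. We also show that a dagger structure on a reduced affinoid is affinoid, give a cohomological criterion for surfaces, and show that dagger structures on threefolds need not be unique.
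\end{abstract}

\tableofcontents

\section{Introduction}

Several constructions in $p$-adic analytic geometry improve when the structure sheaf is replaced by a sheaf of overconvergent functions, as in Grosse-Kl\"onne's dagger analytic varieties \cite{GK}. The first example was de Rham cohomology. A recent one is Soor's theory of quasicoherent sheaves \cite{Soor1}, where overconvergence supplies the excision sequence from which Grothendieck duality is deduced. (See \cite{Soor2,Soor3} for later versions in rigid geometry.) To apply such a theory directly to a rigid variety $X$ one needs a \emph{dagger structure} on $X$, that is, a dagger variety whose completion is $X$. This paper is about the existence and uniqueness of such structures.

We first recall what is known. A smooth affinoid is the completion of a dagger affinoid by Elkik's algebraization theorem \cite{Elkik}, and this dagger affinoid is unique up to isomorphism by Bosch's approximation theorem \cite{Bosch}. A partially proper variety has a canonical dagger structure \cite[Theorem 2.27]{GK}, which its admissible open subsets inherit. Vezzani \cite{Vezzani} proved that smooth dagger varieties and smooth rigid varieties have equivalent categories of motives. Thus no obstruction is visible locally or in motives. One might hope for a global form of Elkik's theorem, saying that a smooth quasi-compact rigid variety has a dagger structure, or at least acquires one after a small deformation. Our first result is that even the weaker statement is false.

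Throughout, $K$ is a complete valued extension of $\bQ_p$, with ring of integers $K^\circ$ and residue field $k$. Let $X$ be a smooth variety over a subfield of $k$. A \emph{lift of $X$ over $K^\circ$} is a smooth formal $K^\circ$-scheme $\fr X$ together with an identification of its special fibre with $X_k$. We call the lift \emph{overconvergent} if its generic fibre $\fr X_K$ has a dagger structure.

\begin{thm}\label{thm:main}(cf.\ \S\ref{sec:applications}).
For every prime $p$ there is a smooth quasi-projective rational variety $X$ over $\Fp$ which lifts over $\bZ_p$, but has no overconvergent lift over $K^\circ$ for any $K$.
\end{thm}

In particular, no lift of $X$ has a generic fibre which is open in a partially proper rigid variety, and $X$ is not the special fibre of a smooth weak formal scheme \cite{Meredith} in mixed characteristic.

The Theorem comes from a general statement. A \emph{constrained system} $\Sigma$ consists of finitely many polynomials in $\bZ[x_1,\dots,x_n,f_1,\dots,f_m]$ and subsets $J_1,\dots,J_m\subseteq\{1,\dots,n\}$. A \emph{solution} in a ring of polynomials or power series in $x$ is a common zero $(f_1,\dots,f_m)$ such that $f_j$ involves only the variables $x_i$ with $i\in J_j$. An \emph{adic pair} $(R,I)$ is a ring $R$ with an ideal $I\ni p$ such that $R=\varprojlim R/I^l$. We write $R\langle x\rangle:=\varprojlim (R/I^l)[x]$. Lifts to an adic pair are defined in \S\ref{sec:deformations}.

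\begin{thm}[Universality]\label{thm:universal}(cf.\ \S\ref{sec:equations}).
From a constrained system $\Sigma$ and a solution $\bar f$ in $\Fp[x]$ one can effectively construct a smooth quasi-projective rational variety $X$ over $\Fp$ with the following properties.
\begin{enumerate}[(i)]
\item $X$ lifts to an adic pair $(R,I)$ if and only if $\bar f$ lifts to a solution in $R\langle x\rangle$.
\item $X$ has an overconvergent lift over $K^\circ$ if and only if $\bar f$ lifts to a solution in $K^\circ\langle x\rangle^\dagger$.
\item If $\bar f$ lifts to a solution in $\bZ[x]$, then $X$ is the reduction of a smooth quasi-projective $\bZ$-scheme.
\end{enumerate}
\end{thm}

Theorem \ref{thm:main} is the case of the equation $g(x)=x+p\,g(x^2)$. Other equations give the following.

\begin{thm}\label{thm:consequences}(cf.\ \S\ref{sec:applications}).
Fix a prime $p$, and consider smooth quasi-projective varieties over $\Fp$.
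\begin{enumerate}[(i)]
\item No algorithm decides whether such a variety, known to lift over $\bZ_p$, has an overconvergent lift. This holds whether $K$ is fixed or allowed to vary.
\item There is such a variety which lifts to $\bZ/p^l$ for every $l$, but does not lift over any $K^\circ$.
\item There is such a variety which lifts over the ring of integers of $\mathbb{C}_p$, but does not lift over $K^\circ$ for any discretely valued $K$.
\end{enumerate}
\end{thm}

For affinoids and in low dimension we can say more precisely what happens. We write $\cT$ for the tangent sheaf.

\begin{thm}\label{thm:low}(cf.\ \S\ref{sec:affinoids}, \S\ref{sec:low}).
\begin{enumerate}[(i)]
\item Every dagger structure on a reduced affinoid variety is a dagger affinoid. Any two are isomorphic.
\item Let $K/\bQ_p$ be finite, and let $Y$ be a smooth separated connected surface over $k$. If $\dim H^1(Y,\cT_Y)<\infty$, then every lift of $Y$ over $K^\circ$ is overconvergent. The converse holds if $\dim H^0(Y,\cT_Y)<\infty$. For instance, the complement of a point in $\bP^2_k$ has a lift which is not overconvergent.
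\item For every $K$ there are two non-isomorphic smooth, separated, quasi-compact dagger threefolds over $K$ with isomorphic completions.
\end{enumerate}
\end{thm}

The threefolds in (iii) have different numbers of global vector fields. So the coherent cohomology to which the duality theory of \cite{Soor1} applies is not an invariant of the underlying rigid variety.

Several ingredients are borrowed. Encoding equations by incidences goes back to von Staudt and Mn\"ev, and underlies Vakil's ``Murphy's law'' \cite{Vakil}. Turning incidences into a smooth variety by blowing up is the method of Liedtke--Satriano \cite{LS} and Achinger--Zdanowicz \cite{AZ}. Their examples are proper, so the unknowns are finitely many scalars; ours are functions. Rewriting functional and differential equations as constrained systems is standard in the theory of Artin approximation \cite{Becker}, \cite[\S5]{Rond}, and the use of Hilbert's tenth problem in Theorem \ref{thm:consequences}(i) follows Denef--Lipshitz \cite{DL}. The example in Theorem \ref{thm:low}(ii) was suggested by Rossi's non-fillable pseudoconcave surfaces \cite{Rossi}. The new steps are the descent theorem for dagger structures in \S\ref{sec:dagger}, and the geometric realization of the constraints in \S\S\ref{sec:lifts}--\ref{sec:universality}. We know of no published example of a smooth rigid variety without a dagger structure, though simple ones such as Example \ref{ex:simple} may be familiar to experts.

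\section{Dagger structures}\label{sec:dagger}

We write $T_m$ for the Tate algebra, $T_m(\varrho)$ for the algebra of the polydisk of radius $\varrho$ with its norm $|\cdot|_\varrho$, $W_m=\bigcup_{\varrho>1}T_m(\varrho)$ for the Washnitzer algebra, and $\bD^m$ for the closed unit polydisk. A dagger structure $X^\dagger$ on $X$ has the same G-topological space as $X$, and its structure sheaf is a subsheaf $\cO^\dagger\subseteq\cO_X$. Sections of $\cO^\dagger$, and completions of morphisms of dagger varieties, are called \emph{overconvergent}. This is a local condition. Unless we say otherwise, polydisks, $\bP^1$ and their products carry their standard dagger structures. On reduced varieties, $|\cdot|$ is the supremum norm.

We use the following results of \cite{GK}. Here $A$ is a dagger algebra and $\widehat A$ is its completion.
\begin{enumerate}[(D1)]
\item $A\to\widehat A$ is faithfully flat with dense image. If $A=W_m/\fr a$, then $\widehat A=T_m/\fr aT_m$, compatibly with the quotient norms \cite[1.6, 1.7]{GK}.
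\item Power-bounded elements $a_1,\dots,a_m\in A$ define a homomorphism $W_m\to A$. It is surjective if and only if $T_m\to\widehat A$ is \cite[1.9, 1.12]{GK}.
\item (Bosch.) A power-bounded solution in $\widehat A$ of a system of equations in $A\langle Y_1,\dots,Y_m\rangle^\dagger$ is a limit of such solutions in $A$. An isomorphism between the completions of two dagger algebras is a limit of isomorphisms between the dagger algebras \cite[1.13, 1.15]{GK}.
\item A morphism of dagger varieties is a closed immersion, an open immersion or an isomorphism if and only if its completion is \cite[2.19]{GK}.
\end{enumerate}

\subsection{Affinoids}\label{sec:affinoids}

The following Lemma contains all the estimates we need. It perturbs the usual splitting of a Laurent series.

\begin{lem}\label{lem:splitting}
Let $X$ be a reduced rigid variety with a dagger structure, and let $(a,t):X\to\bD^m\times\bP^1$ be a closed immersion, not assumed overconvergent. Put $X_0=\{|t|\le1\}$, $X_\infty=\{|t|\ge1\}$ and $X_{0\infty}=X_0\cap X_\infty$. Assume that $X_0^\dagger$ and $X_\infty^\dagger$ are dagger affinoids. Then:
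\begin{enumerate}[(i)]
\item There is a constant $c'$ such that every $h\in\cO^\dagger(X_{0\infty})$ can be written as $h_0-h_\infty$, with $h_i\in\cO^\dagger(X_i)$ and $|h_i|\le c'|h|$.
\item $\cO^\dagger(X)$ is dense in $\cO(X)$.
\item There is an overconvergent morphism $t':X\to\bP^1$ such that $|t'-t|<1$ on $X_0$ and $|1/t'-1/t|<1$ on $X_\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
(i): Denote the variables of $T_{m+2}$ by $Z=(Z_1,\dots,Z_m)$, $T$, $S$. The tuple $(a,t,1/t)$ defines a surjection $T_{m+2}\to\cO(X_{0\infty})$. Choose $c\ge1$ such that every $h$ has a preimage of norm at most $c|h|$, and fix $\delta<1/(4c)$. Choose overconvergent tuples $(a_0,t_0)$ on $X_0$ and $(a_\infty,s_\infty)$ on $X_\infty$ within $\delta$ of $(a,t)$ and $(a,1/t)$ respectively. Then $X_{0\infty}^\dagger=\{|t_0|\ge1\}\subseteq X_0^\dagger$ is a dagger affinoid.

The homomorphism $\varphi:T_{m+2}\to\cO(X_{0\infty})$ defined by $(a_0,t_0,1/t_0)$ differs from the previous one by an operator of norm at most $\delta$. It is therefore surjective, with the same constant $c$. By (D1) and (D2), each $h\in\cO^\dagger(X_{0\infty})$ equals $\varphi(F)$ for some $F\in W_{m+2}$ with $|F|_1\le2c|h|$. In particular there is a tuple $\Theta$ in $W_{m+2}$ with
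\[
\varphi(\Theta)=(a_\infty-a_0,\ s_\infty-1/t_0),\qquad |\Theta|_1<1/2 .
\]
Given $h$ and $F$, choose $\varrho>1$ such that $F$ and $\Theta$ lie in $T_{m+2}(\varrho)$ and $|\Theta|_\varrho\le1/2$.

For $G\in T_{m+2}(\varrho)$, replace $T^iS^j$ by $T^{i-j}$ if $i\ge j$, and by $S^{j-i}$ if $i<j$. This gives series $G_+(Z,T)$ and $G_-(Z,S)$ with $\varphi(G)=\varphi(G_++G_-)$ and $|G_\pm|_r\le|G|_r$ for $1\le r\le\varrho$. Define a linear operator $L$ by
\[
LG:=G_-(Z,S)-G_-\big((Z,S)+\Theta\big).
\]
Then $|LG|_r\le\frac12|G|_r$ for $1\le r\le\varrho$, and
\[
\varphi(G-LG)=G_+(a_0,t_0)+G_-(a_\infty,s_\infty).
\]
Take $G=\sum_{j\ge0}L^jF$, which converges in $T_{m+2}(\varrho)$. The left side is then $h$. By (D2), the two terms on the right are overconvergent on $X_0$ and $X_\infty$ respectively. Their norms are at most $|G|_1\le2c|h|$.

(ii): Approximate $f\in\cO(X)$ by $f_i\in\cO^\dagger(X_i)$, and write $f_0-f_\infty=h_0-h_\infty$ as in (i). The functions $f_i-h_i$ glue to an approximation of $f$.

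(iii): Choose new overconvergent approximations $t_0$, $s_\infty$ of $t$, $1/t$, and write $\log(t_0s_\infty)=h_0-h_\infty$ as in (i). If the approximations are close enough, the logarithm and the functions $t_0\exp(-h_0)$ and $s_\infty\exp(h_\infty)$ are defined and overconvergent, by (D2). The last two are inverse to each other on $X_{0\infty}$, and they define $t'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}(i)]
Let $X$ be a reduced affinoid with a dagger structure. Call an affinoid subdomain $U$ \emph{good} if $U^\dagger$ is a dagger affinoid. Finitely many good subdomains cover $X$. A rational subdomain of a good one is good, because its defining functions can be chosen overconvergent. By the refinements in the proof of Tate's acyclicity theorem \cite[\S8.2.2]{BGR}, finitely many subdivisions of the form $U=U(f)\cup U(1/f)$ lead from $X$ to rational subdomains, each contained in a member of the given cover. So it suffices to show that $X$ is good if $X(f)$ and $X(1/f)$ are.

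Choose a closed immersion $a:X\to\bD^m$. Lemma \ref{lem:splitting}(ii) applies to $(a,f)$. A small perturbation of $a$ is still a closed immersion, so we may take $a$ overconvergent. By (D4), $X^\dagger$ is closed in the dagger polydisk, and hence is affinoid. Uniqueness follows from (D3).
\end{proof}

From now on we use freely that a dagger structure on a reduced affinoid is affinoid, and so is determined by its ring of global sections. In particular the assumption on $X_0^\dagger$ and $X_\infty^\dagger$ in Lemma \ref{lem:splitting} always holds.

\subsection{Descent of dagger structures}

\begin{lem}\label{lem:sections}
\begin{enumerate}[(i)]
\item A morphism of dagger affinoids has a section if its completion has one.
\item Let $z:\fr Y\to\widehat\bA^d$ be an \'etale morphism of affine formal $K^\circ$-schemes. Then $\fr Y_K$ has a dagger structure with the following property. A morphism $g:X\to\fr Y_K$, from a reduced variety with a dagger structure, is overconvergent if and only if $z\circ g$ is.
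\end{enumerate}
\end{lem}

\begin{proof}
(i): A section of $\operatorname{Sp}(A\langle Y\rangle^\dagger/\fr b)\to\operatorname{Sp}(A)$ is a power-bounded zero of $\fr b$, so this is (D3).

(ii): Lift $z \bmod p$ to an \'etale $K^\circ[z]$-algebra $E$. Its completion is $\cO(\fr Y)$. Thus $\fr Y_K$ is an affinoid open subset of the analytification of $\operatorname{Spec}E[1/p]$, and inherits a dagger structure for which $z$ is overconvergent. Suppose that $z\circ g$ is overconvergent; we may assume $X$ affinoid. Let $e$ be a finite tuple of generators of $E$. Then $g^*e$ solves the equations presenting $E$, and these have coefficients in $\cO^\dagger(X)$. By (D3) there is an overconvergent solution $e'$ with $|e'-g^*e|<1$. As $E$ is \'etale, the two solutions agree at every point of $X$. So $g^*e=e'$, and $g$ is overconvergent by (D2).
\end{proof}

\begin{prop}\label{prop:descent}
Let $\fr Y$ be a smooth formal $K^\circ$-scheme. Let $\pi:\fr X\to\fr Y$ be either the projection from $\fr Y\times\bP^1$, or the blow-up along a smooth closed formal subscheme $\fr C$ of pure codimension $2$. Suppose that $X=\fr X_K$ has a dagger structure. Then $Y=\fr Y_K$ has a unique dagger structure for which $\pi$ is overconvergent. In the second case, $C=\fr C_K$ is a closed dagger subvariety.
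\end{prop}

\begin{proof}
Since uniqueness is part of the claim, we may work locally on $\fr Y$. So assume that $\fr Y$ is affine with an \'etale map $z$ to $\widehat\bA^d$. In the second case assume also that $\fr C$ is \'etale over $\widehat\bA^{d-2}$ and is cut out by two functions. In both cases $X$ is closed in $Y\times\bP^1$, and $\cO(X)=\cO(Y)$. We use the notation $X_0,X_\infty$ of Lemma \ref{lem:splitting}.

By Lemma \ref{lem:splitting}(ii) we can change $z$ by elements of $p\cO(\fr Y)$ so that $z\circ\pi$ becomes overconvergent. Then $z$ is still \'etale, and Lemma \ref{lem:sections}(ii) gives existence.

Now let $A\subseteq\cO(Y)$ be any dagger structure for which $\pi$ is overconvergent. For uniqueness we show that $A=\cO^\dagger(X)$. In the first case, $X_0\to Y$ has an overconvergent section $\sigma$ by Lemma \ref{lem:sections}(i). If $\pi^*f$ is overconvergent, then so is $f=\sigma^*\pi^*f$.

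In the second case, the exceptional divisor $E\subseteq X$ is the zero locus of the Jacobian determinant of $\pi$, and so is a closed dagger subvariety. By density, we can choose \'etale coordinates on $\fr C$ which are restrictions of elements of $A$. Give $C$ the dagger structure which Lemma \ref{lem:sections}(ii) attaches to them. Then $E\cap X_0\to C$ is overconvergent, and so it has an overconvergent section. Composing this section with $\pi$ shows that $C\to Y$ is overconvergent. By (D4), $C$ is a closed dagger subvariety.

By (D1), the ideal of $\fr C$ therefore has two generators $u,v$ lying in $A$. Use them to embed $X$ in $Y\times\bP^1$. By faithful flatness, $v/u$ is overconvergent on $X_0$ and $u/v$ is overconvergent on $X_\infty$. By (D4), $X^\dagger$ is the hypersurface $uT_1=vT_0$ in $Y^\dagger\times\bP^1$, so its structure sheaf is resolved by $\cO(-1)\to\cO$. By the splitting of Laurent series, the \v Cech complex of $\cO(-1)$ for the cover by two disks is acyclic, and that of $\cO$ has cohomology $A$ in degree $0$. Hence $\cO^\dagger(X)=A$.
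\end{proof}

The next construction records a map to $\bP^1$ in the moduli of a family of rational surfaces.

\begin{defn}
Let $S$ be a smooth scheme or formal scheme, and let $\nu:S\to\bP^1$ be a morphism. A \emph{marking of $\nu$} is the blow-up of $S\times\bP^1\times\bP^1$ along four disjoint sections whose first coordinates are $0,1,\infty,\nu$. We write $G(S,\nu)$ for the marking given by $(0,0)$, $(1,0)$, $(\infty,0)$ and $(\nu,\infty)$.
\end{defn}

\begin{prop}\label{prop:marking}
Let $\fr S$ be a smooth formal $K^\circ$-scheme, and let $q:\fr G\to\fr S$ be a marking of $\nu$. A dagger structure on $\fr G_K$ induces one on $\fr S_K$ such that:
\begin{enumerate}[(i)]
\item $\nu$ is overconvergent;
\item a morphism $\nu':\fr S_K\to\bP^1$ is overconvergent if and only if $\nu'\circ q$ is.
\end{enumerate}
\end{prop}

\begin{proof}
Put $S=\fr S_K$. Three applications of Proposition \ref{prop:descent} give dagger structures, not assumed to be products, for which the maps
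\[
\fr G_K\to S\times\bP^1\times\bP^1\to S\times\bP^1\to S
\]
are overconvergent. Here the middle map forgets the last factor. The four centres are closed dagger subvarieties, and by (D4) they map isomorphically to $S^\dagger$. So the sections $0,1,\infty,\nu$ of $S\times\bP^1\to S$ are overconvergent.

Locally on $\fr S$, Lemma \ref{lem:splitting}(iii) gives an overconvergent map $t':S\times\bP^1\to\bP^1$ which is close to the projection, and so is an isomorphism on each fibre. Then $\nu$ is the cross-ratio of the values of $t'$ on the four sections. This proves (i).

Locally on $\fr S$ the map $q$ has sections, for example inside an exceptional divisor. By Lemma \ref{lem:sections}(i) it has overconvergent sections locally, and (ii) follows.
\end{proof}

\begin{example}\label{ex:simple}
Let $g\in K^\circ\langle x\rangle$ be a series which is not overconvergent. Then $G(G(\widehat\bA^1,x),g)_K$ has no dagger structure. Indeed, such a structure would induce one on the disk for which both $x$ and $g$ are overconvergent, and by (D4) this would be the standard one.
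\end{example}

In this Example the obstruction disappears when $g$ is truncated to a polynomial. To prove Theorem \ref{thm:main} we must arrange that the special fibre alone determines $g$.

\section{Lifts of blow-ups}\label{sec:lifts}

\subsection{Deformation theory}\label{sec:deformations}

In this section $(R,I)$ is an adic pair, and varieties are smooth, separated and of finite type over $\Fp$. A \emph{lift} of a variety $S$ to $(R,I)$ is a compatible system $\fr S=(S_l)_{l\ge1}$ of smooth $R/I^l$-schemes with $S_1=S\otimes R/I$. Lifts of closed subschemes are required to be flat. By finite presentation, every lift over $K^\circ$ is a lift to $(K^\circ,(\varpi))$ for some $\varpi$ with $|p|\le|\varpi|<1$.

The step from level $l$ to level $l+1$ is controlled by groups of the form $H^i(S,\mathcal F)\otimes_{\Fp}I^l/I^{l+1}$. So no finiteness assumption on $R$ is needed in the following standard facts; for (i) compare \cite{LS,AZ}.

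\begin{lem}\label{lem:deform}
Let $S$ be a variety.
\begin{enumerate}[(i)]
\item Let $Z\subseteq S$ be smooth and closed, of codimension at least $2$. Every lift of $\operatorname{Bl}_ZS$ is the blow-up of a lift of $S$ along a lift of $Z$.
\item If $H^1(S,\cO)=0$, every lift of $S\times\bP^1$ has the form $\fr S\times\bP^1$. Moreover, an isomorphism modulo $I$ between line bundles on $\fr S$ lifts to an isomorphism.
\item If $H^1(S,\cT_S)=0$, any two lifts of $S$ are isomorphic.
\item Let $\mathcal L$ be a line bundle on a lift $\fr S$, lifting a line bundle $L$ on $S$. A family of sections of $\mathcal L$ which reduces to a basis of $H^0(S,L)$ is an $R/I^l$-basis of $H^0(S_l,\mathcal L)$ for every $l$.
\item Let $\nu:S\to\bP^1$ satisfy $H^0(\bP^1,\cT)\cong H^0(S,\nu^*\cT)$ by pullback. Any two lifts of $\nu$ to a given lift $\fr S$ differ by an element of $\operatorname{PGL}_2(R)$.
\end{enumerate}
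\end{lem}

\begin{proof}
In each case we use induction on $l$. Put $V=I^l/I^{l+1}$.

(i): Let $\pi:S'\to S$ be the blow-up and $\mathcal N$ the normal bundle of $Z$. The cokernel of $\cT_{S'}\hookrightarrow\pi^*\cT_S$ is the bundle $\pi^*\mathcal N/\cO(-1)$ on the exceptional divisor \cite[Lemma 15.4]{Fulton}. Hence $R\pi_*\cT_{S'}=\ker(\cT_S\to\mathcal N)=:\mathcal K$. Over the open subsets of $S$, the extensions of a pair $(S_l,Z_l)$ to level $l+1$ form a gerbe with band $\mathcal K\otimes V$. Since $R^1\pi_*\cT_{S'}=0$, the extensions of $\operatorname{Bl}_{Z_l}S_l$ also form a gerbe on $S$, with band $\pi_*\cT_{S'}\otimes V$. Blowing up is a morphism of gerbes which is an isomorphism on bands. It is therefore an equivalence.

(ii): The map $H^i(S,\cT_S)\to H^i(S\times\bP^1,\cT)$ is bijective for $i=1$ and injective for $i=2$. So every extension of $S_l\times\bP^1$ comes from one of $S_l$. The obstruction in the second statement lies in $H^1(S,\cO)\otimes V$.

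(iii): The obstruction to extending an isomorphism lies in $H^1(S,\cT_S)\otimes V$.

(iv): Use the exact sequence $0\to H^0(S,L)\otimes V\to H^0(S_{l+1},\mathcal L)\to H^0(S_l,\mathcal L)$.

(v): Two lifts which agree at level $l$ differ at level $l+1$ by an element of $H^0(S,\nu^*\cT)\otimes V=\operatorname{Lie}(\operatorname{PGL}_2)\otimes V$, and $\operatorname{PGL}_2$ is smooth.
\end{proof}

\subsection{Configurations}

We now attach a smooth variety to an arbitrary pattern of inclusions between smooth subvarieties. No transversality is needed, because each subvariety is placed in its own fibre of an auxiliary projection.

Let $M=(\bP^1)^N$ over $\bZ$. Fix a finite directed graph with vertex set $\mathcal A$, where $|\mathcal A|\ge2$, with no loops and at most one edge between any two vertices. Fix open subschemes $M_a\subseteq M$ for $a\in\mathcal A$, whose complements have codimension at least $3$ in every fibre over $\bZ$. We require that $M_b\subseteq M_a$ for every edge $a\to b$.

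\begin{defn}
A \emph{configuration} $C$ over a ring, or over an adic pair, is a family of smooth closed (formal) subschemes $C_a\subseteq M_a$, everywhere of positive codimension, such that $C_a$ is a closed subscheme of $C_b$ for every edge $a\to b$.
\end{defn}

Put $\Lambda=(\bP^1)^{\mathcal A}$. Let $\lambda_a\in\Lambda$ be the point whose $a$-th coordinate is $1$ and whose other coordinates are $0$. For an edge $a\to b$, let $\ell_{ab}\cong\bP^1$ be the closure of the line $(1-t)\lambda_a+t\lambda_b$. Two of these curves meet only at a common vertex $\lambda_c$, and their tangent directions there are distinct in every characteristic. Put $P=M\times\Lambda=(\bP^1)^r$ and
\[
Y:=P\setminus\Big(\bigcup_a(M\setminus M_a)\times\lambda_a\ \cup\ \bigcup_{a\to b}(M\setminus M_a)\times\ell_{ab}\Big).
\]
The complement of $Y$ has codimension at least $3$, and the fibre of $Y$ over $\lambda_a$ is $M_a$.

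Let $C$ be a configuration. Then
\[
N_a:=C_a\times\lambda_a,\qquad Z_{ab}:=C_a\times\ell_{ab}
\]
are smooth and closed in $Y$, of codimension at least $2$. Let $Y'$ be the blow-up of $Y$ along $\bigsqcup_aN_a$, with exceptional divisors $E_a$. The centre meets $Z_{ab}$ in the Cartier divisor $C_a\times\{\lambda_a,\lambda_b\}$, so $Z_{ab}$ is isomorphic to its strict transform. These strict transforms are pairwise disjoint, by the statement about tangent directions. Let $S_0$ be the blow-up of $Y'$ along their union, and let $\mu=(\mu_1,\dots,\mu_r):S_0\to P$ be the natural map. Finally put
\[
S_j:=G(S_{j-1},\mu_j)\quad(1\le j\le r),\qquad X(C):=S_r,
\]
where $\mu_j$ is pulled back to $S_{j-1}$. The construction commutes with base change. Over a ring, $X(C)$ is smooth and quasi-projective, with rational fibres.

Suppose now that $C$ is defined over $\Fp$. For every vector bundle $\mathcal F$ on $P$, and $S$ any of $Y,S_0,\dots,S_r$, pullback gives
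\begin{equation}\label{eq:hartogs}
H^i(P,\mathcal F)\cong H^i(S,\mathcal F)\qquad(i=0,1).
\end{equation}
For $Y$ this holds because the complement has codimension at least $3$. Each later step is a morphism $\pi$ with $R\pi_*\cO=\cO$.

\begin{prop}\label{prop:config}
Let $C$ be a configuration over $\Fp$, and let $\fr X$ be a lift of $X(C)$ to $(R,I)$. The tower above lifts to
\[
\fr X=\fr S_r\to\dots\to\fr S_0\to\fr Y'\to\widehat Y_R,
\]
where $\widehat Y_R$ is the standard lift of $Y$. Write $\tilde\mu:\fr S_0\to\widehat P_R$ for the resulting map. Then:
\begin{enumerate}[(i)]
\item $\fr S_j\to\fr S_{j-1}$ is a marking of $\gamma_j\circ\tilde\mu_j$ for some $\gamma_j\in\operatorname{PGL}_2(R)$.
\item The last two maps are the blow-ups along lifts $\fr Z_{ab}$ of the $Z_{ab}$, and lifts $\fr N_a$ of the $N_a$.
\item Projection to $M$ identifies $\fr N_a$ with a closed formal subscheme $\fr C_a$ of $M_a$, and the $\fr C_a$ form a configuration lifting $C$.
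\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:hartogs} and Lemma \ref{lem:deform}(i), (ii), a lift of $S_j$ is the blow-up of some $\fr S_{j-1}\times\bP^1\times\bP^1$ along lifts of the four sections. These lifts are again sections. After an automorphism of $\fr S_{j-1}\times\bP^1$ over $\fr S_{j-1}$, their first coordinates are $0,1,\infty$ and a lift $\nu_j$ of $\mu_j$. Descending induction produces $\fr S_0$. Two more applications of Lemma \ref{lem:deform}(i) give (ii), with some lift of $Y$ at the bottom. This lift is the standard one, since $H^1(Y,\cT)=H^1(P,\cT)=0$. Now (i) follows from \eqref{eq:hartogs} and Lemma \ref{lem:deform}(v), applied to $\nu_j$ and $\tilde\mu_j$.

(iii): The map $\fr N_a\to M_a$ is a closed immersion because it is one modulo $I$. Let $a\to b$ be an edge. Let $U\subseteq C_a$ be an affine open subset contained in an affine open subset of $M$. By Lemma \ref{lem:deform}(ii), the part of $\fr Z_{ab}$ over $U$ has the form $\fr U\times\bP^1$. As $\cO(\fr U\times\bP^1)=\cO(\fr U)$, its map to $M$ factors through a map $\iota:\fr U\to M$.

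The exceptional divisors of $\fr Y'$ over $\fr N_a$ and $\fr N_b$ meet $\fr U\times\bP^1$ in relative Cartier divisors lifting $U\times\lambda_a$ and $U\times\lambda_b$. These are therefore sections over $\fr U$. Restricting to them shows that $\iota$ factors through both $\fr C_a$ and $\fr C_b$. The map $\fr U\to\fr C_a$ is an open immersion, because it is one modulo $I$ and both sides are flat. As $U$ varies these maps cover $\fr C_a$. Hence $\fr C_a\subseteq\fr C_b$.
\end{proof}

\section{Universality}\label{sec:universality}

\subsection{The configuration of a constrained system}\label{sec:equations}

Put $u(T)=T(T-1)$ and $v(T)=T^2(T-1)$. The following Lemma lets us express the constraints using only finite maps.

\begin{lem}\label{lem:uv}
For every ring $B$ one has $B[u]\cap B[v]=B$ inside $B[T]$.
\end{lem}

\begin{proof}
Suppose that $F(u)=G(v)$. After subtracting a constant, $F(0)=G(0)=0$. If $F$ and $G$ are not both zero then neither is; let $\alpha,\beta\ge1$ be their orders at $0$. Comparing orders in $B[[T]]$ gives $\alpha=2\beta$. Comparing orders in $B[[T-1]]$ gives $\alpha=\beta$. This is a contradiction.
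\end{proof}

Fix $\Sigma$ and $\bar f$, with $m\ge1$. We may add unconstrained unknowns which are required to equal given integer polynomials in $x$ and $f$, as this does not change the solutions. We do this for all $u(x_i)$ and $v(x_i)$, and for all subexpressions of the equations. We refer to the $x_i$ and all the unknowns together as \emph{coordinates}. After also adding copies of coordinates, we may assume that every equation has one of the forms
\begin{equation}\label{eq:basic}
w=0,\qquad w=1,\qquad w=w'+w'',\qquad w=w'w'',
\end{equation}
where $w,w',w''$ are distinct coordinates. We still write $f$ for the enlarged tuple of unknowns.

For $c=(j,\phi)$, with $1\le j\le m$ and $\phi\in\{u,v\}$, let $y^c$ be the $n$-tuple of coordinates whose $i$-th entry is $x_i$ if $i\in J_j$, and the coordinate standing for $\phi(x_i)$ otherwise. Lemma \ref{lem:uv}, applied to each $x_i$ with $i\notin J_j$, shows for every ring $B$ that
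\begin{equation}\label{eq:constraint}
B[y^{(j,u)}]\cap B[y^{(j,v)}]=B[x_i:i\in J_j]\quad\text{inside }B[x].
\end{equation}

Let $M=(\bP^1)^N$ have one factor for each coordinate, and three further factors with coordinates $d_1,d_2,d_3$. Put $D=\{d_1=d_2=d_3=0\}$. We define a graph, open subschemes $M_a$, and a configuration $C=C(\bar f)$. There are four kinds of vertices.

\begin{enumerate}[(a)]
\item \emph{Constraints.} For each $c=(j,\phi)$, let $D_c\subseteq D$ be the open subscheme where all entries of $y^c$ are finite. Put $M_c=(M\setminus D)\cup D_c$. Let $C_c\subseteq D_c$ be the locus where the coordinate $f_j$ equals $\bar f_j(x_i:i\in J_j)$. It is the product of $\bA^n$, with coordinates $y^c$, and a power of $\bP^1$.

\item \emph{The solution.} There is one vertex $\Gamma$. Put $M_\Gamma=\bigcup_cM_c$ and $C_\Gamma=\{(x,\bar f(x),0):x\in\bA^n\}$. Each map $y^c:C_\Gamma\to\bA^n$ is finite, so $C_\Gamma$ is closed in each $M_c$, and hence in $M_\Gamma$. We draw an edge $\Gamma\to c$ for every $c$.

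\item \emph{Hypersurfaces.} Let $H\subseteq M$ be one of the $3N$ hypersurfaces $w=0,1,\infty$, or the closure of the locus defined by one of the equations \eqref{eq:basic} of the system. An inspection of the affine charts shows that $H$ is smooth over $\bZ$, except along $w=w'=w''=\infty$ when the equation is $w=w'+w''$. Let $M_H$ be $M_\Gamma$ with this singular locus removed, and put $C_H=H\cap M_H$. We draw an edge $\Gamma\to H$ if $H$ comes from an equation of the system.

\item \emph{Points.} For each $e\in\{0,1,\infty\}^N$ with $d_1(e)=1$, put $M_e=M$ and $C_e=\{e\}$. We draw an edge $e\to H$ whenever $e$ is a $\bZ$-point of $H\cap M_H$.
\end{enumerate}

The graph and the open subschemes $M_a$ satisfy the conditions of \S\ref{sec:lifts}, and do not depend on $\bar f$. The same formulas attach a configuration $C(f)$ to any solution $f$ in $\bZ[x]$ or in $R\langle x\rangle$.

\begin{prop}\label{prop:solution}
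Let $\fr C$ be a configuration over $(R,I)$ lifting $C(\bar f)$. After applying an element of $\operatorname{PGL}_2(R)^N$ congruent to $1$ modulo $I$, the formal scheme $\fr C_\Gamma$ is the graph of a tuple $(f,d)$ in $R\langle x\rangle$, where $f$ is a solution lifting $\bar f$.
\end{prop}

\begin{proof}
The complement of $M_H$ has codimension at least $3$. So $H^1(M_H,\cO)=0$ over $\Fp$, and line bundles on $M$ have the same sections on $M_H$ as on $M$. By Lemma \ref{lem:deform}(ii) and (iv), $\fr C_H$ is cut out by a form $\Phi_H$ with coefficients in $R$. This form has the multidegree of $H$, and reduces to the equation of $H$.

In particular the hypersurfaces $w=0,1,\infty$ lift to three $R$-points of the corresponding $\bP^1$. We use $\operatorname{PGL}_2(R)^N$ to move these back to $0,1,\infty$. Each $\fr C_e$ lies on the $N$ coordinate hypersurfaces through $e$, so $\fr C_e=\{e\}$.

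Let $H$ be a sum or product equation. Then $\Phi_H$ is a linear combination of the eight monomials which have degree at most one in each of $w,w',w''$. Its value at a point of $\{0,\infty\}^3$ is a single coefficient. For the product, $\Phi_H$ vanishes at the six such points other than $(\infty,0,0)$ and $(0,\infty,\infty)$, and at $(1,1,1)$. So it is a unit multiple of $w-w'w''$. For the sum, $\Phi_H$ vanishes at $(0,0,0)$, at the three permutations of $(\infty,\infty,0)$, and at $(\infty,\infty,1)$, $(1,1,0)$ and $(1,0,1)$. So it is a unit multiple of $w-w'-w''$.

The map $x:\fr C_\Gamma\to\widehat\bA^n_R$ is an isomorphism, since it is one modulo $I$. Hence $\fr C_\Gamma$ is the graph of some $(f,d)$. The edges $\Gamma\to H$ show that $f$ satisfies the equations \eqref{eq:basic}.

Finally let $c=(j,\phi)$. The coordinates $y^c$ and $f_j$ are regular functions on $\fr C_c$, and $H^0(C_c,\cO)=\Fp[y^c]$. By Lemma \ref{lem:deform}(iv), $f_j$ is a polynomial in $y^c$ on $\fr C_c$ modulo each $I^l$. The same then holds on $\fr C_\Gamma\subseteq\fr C_c$. By \eqref{eq:constraint}, $f_j$ involves only the $x_i$ with $i\in J_j$.
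\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Put $X=X(C(\bar f))$. Every step of its construction is effective. If $f$ is a solution lifting $\bar f$, then $X(C(f))$ is a lift of $X$. This proves (iii) and one direction of (i). The other direction follows from Propositions \ref{prop:config} and \ref{prop:solution}.

(ii): Suppose that $f$ is an overconvergent solution. The generic fibre of $\widehat Y_{K^\circ}$ is open in $(\bP^1)^r$, and the generic fibres of the $N_a$ and $Z_{ab}$ are closed dagger subvarieties of it. The blow-up of a smooth variety along a smooth centre is locally given, in a product with projective space, by the equations $g_iT_j=g_jT_i$. So it exists for dagger varieties and commutes with completion. The whole construction of $X(C(f))_K$ can therefore be carried out with dagger varieties.

Conversely, let $\fr X$ be an overconvergent lift. Form the tower of Proposition \ref{prop:config}, and normalize it as in Proposition \ref{prop:solution}. We obtain a solution $f$ in $K^\circ\langle x\rangle$, and must show that it is overconvergent. Applying Proposition \ref{prop:marking} $r$ times gives a dagger structure on $(\fr S_0)_K$ for which $\tilde\mu$ is overconvergent.

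Let $\fr E\subseteq\fr Y'$ be the exceptional divisor over $\fr N_\Gamma\cong\widehat\bA^n$. On the special fibre, the $\Gamma$-th coordinate direction of $\Lambda$ defines a section of $E_\Gamma\to N_\Gamma$ which avoids the strict transforms of all the $Z_{ab}$. By smoothness it lifts to a section $\sigma:\widehat\bA^n\to\fr E$. Near the image of $\sigma$, the map $\fr S_0\to\fr Y'$ is an isomorphism.

Cover $\widehat\bA^n$ by affine open subsets $\fr U$, each admitting an affine open neighbourhood $\fr V\subseteq\fr S_0$ of $\sigma(\fr U)$ such that $x\circ\tilde\mu$ maps $\fr V$ to $\fr U$, and $\fr V$ meets no exceptional divisor other than $\fr E$. The Jacobian determinant of $\tilde\mu$ defines a closed dagger subvariety $E'$ of the dagger affinoid $\fr V_K^\dagger$, whose support is $(\fr E\cap\fr V)_K$. The map $x\circ\tilde\mu:E'\to\fr U_K$ is overconvergent for the standard dagger structure on $\fr U_K\subseteq\bD^n$, and $\sigma$ is a section of its completion. By Lemma \ref{lem:sections}(i) it has an overconvergent section $\sigma'$.

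Now $\tilde\mu$ maps the points of $E'$ to $(\fr N_\Gamma)_K$. So the $M$-component of $\tilde\mu\circ\sigma'$ is $x\mapsto(x,f(x),d(x))$. Hence $f$ is overconvergent on each $\fr U_K$, and therefore on $\bD^n$.
\end{proof}

\subsection{Functional equations}\label{sec:applications}

\begin{lem}\label{lem:functional}
Theorem \ref{thm:universal} remains true if the equations may also involve partial derivatives of the unknowns, and their compositions with polynomial maps defined over $\bZ$.
\end{lem}

\begin{proof}
We use the device of \cite{Becker}, \cite[\S5]{Rond}. To express $h(x)=f(\theta(x))$, introduce a second set of variables $x'$, an unknown $f'$ involving only $x'$, and unconstrained unknowns $q_i,q_i'$, subject to
\[
f'(x')-f(x)=\sum_i(x_i'-x_i)q_i,\qquad f'(x')-h(x)=\sum_i(x_i'-\theta_i(x))q_i'.
\]
Setting $x'=x$ and then $x'=\theta(x)$ shows that these equations imply $h=f\circ\theta$. Similarly, $h=\partial f/\partial x_i$ is implied by
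\[
f(x_1,\dots,x_i+t,\dots,x_n)-f(x)=t\,h(x)+t^2q(x,t).
\]
Conversely, given $f$, the auxiliary unknowns can be taken to be successive difference quotients. These commute with change of coefficients, and preserve both polynomials and overconvergent series. We extend $\bar f$ by the same formulas.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Lemma \ref{lem:functional} to
\[
g(x)=x+p\,g(x^2),\qquad \bar g=x .
\]
In $K^\circ\langle x\rangle$ this has the unique solution $g=\sum_{j\ge0}p^jx^{2^j}$. It lies in $\bZ_p\langle x\rangle$, and its radius of convergence is exactly $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:consequences}]
(i): Let $Q\in\bZ[T_1,\dots,T_s]$. Take unknowns $g(x)$, $h(y_1,\dots,y_s)$ and a constant $c$, subject to
\[
g(x)=x+c\,g(x^2),\qquad Q(y_1\partial_1,\dots,y_s\partial_s)h=0,\qquad h(1,\dots,1)=p-c .
\]
Let $X_Q$ be the variety attached to the solution $(\bar g,\bar h,\bar c)=(x,0,0)$. It always lifts over $\bZ_p$, since we can take $h=0$ and $c=p$. If $Q$ has a zero $\alpha\in\mathbb N^s$, then $(x,py^\alpha,0)$ is a polynomial solution, so $X_Q$ has an overconvergent lift over every $K^\circ$. If $Q$ has no such zero, then every solution over $K^\circ$ has $h=0$, hence $c=p$, and $g$ is not overconvergent. By Matiyasevich's theorem \cite{Mat}, no algorithm distinguishes these two cases.

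(ii): Take $(1-px)\,g(px)=p$ and $\bar g=0$. Modulo $p^l$ this is solved by $g=p(1+x+\dots+x^l)$. Over $K^\circ$ it forces every coefficient of $g$ to equal $p$, which is impossible in $K^\circ\langle x\rangle$.

(iii): Take unknowns $g(x)$, $h(x)$, $q(x,y)$, all zero modulo $p$, subject to
\[
\begin{gathered}
g(x)g(y)=h(xy)+x\,q(x,xy)+y\,q(y,xy),\\
g(0)=p,\qquad h(x)=p^2+p^2x\,g(px).
\end{gathered}
\]
For $g=\sum b_jx^j$ in $K^\circ\langle x\rangle$, the first equation has a unique solution $(h,q)$, and $h=\sum b_j^2x^j$. Writing $b_j=p^ja_j$, the other two equations become $a_0=p$ and $a_{j+1}^2=a_j$. This is impossible in a discretely valued field. Over $\mathbb C_p$, any such sequence gives a solution which is divisible by $p$.
\end{proof}

\section{Surfaces and threefolds}\label{sec:low}

\subsection{Existence for surfaces}

In this subsection $K/\bQ_p$ is finite, with uniformizer $\varpi$. A smooth, connected, separated, quasi-compact curve over $K$ is affinoid or projective \cite{FM}, and so has a dagger structure. Surfaces are thus the first case of interest.

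\begin{lem}\label{lem:twoaffines}
A smooth separated connected surface $Y$ over $k$ which is not proper is the union of two affine open subsets.
\end{lem}

\begin{proof}
Choose a smooth projective compactification $\overline Y$. Let $B$ be a nonempty finite set of closed points of $\overline Y\setminus Y$ which contains all its isolated points. By \cite{Poonen} there is a smooth hypersurface section $D_0$ through $B$; it is connected. The group $\operatorname{Pic}^0(D_0)$ is finite, so $\cO(l)|_{D_0}\cong\cO(l'B)$ for some $l,l'>0$. After passing to a multiple, the section with divisor $l'B$ extends to $\overline Y$. It defines an ample divisor $D_1$ with $D_0\cap D_1=B$. The sets $Y\setminus D_i$ cover $Y$. Each is the complement of a divisor in the smooth affine surface $\overline Y\setminus D_i$, and so is affine.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}(ii)]
If $Y$ is proper then so is the generic fibre of any lift \cite{Lut}, and \cite[Theorem 2.27]{GK} applies. Otherwise write $Y=U_0\cup U_1$ as in Lemma \ref{lem:twoaffines}. Lift $U_0$, $U_1$ and $U_0\cap U_1$ to smooth affine $K^\circ$-schemes \cite{Elkik}, and let $A_0,A_1,A$ be the weak completions of their coordinate rings. By smoothness and (D3), the restriction maps lift to $r_i:A_i\to A$. Fix generators $a=(a_1,\dots,a_m)$ of the coordinate ring underlying $A$.

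Let $\mathcal G$ be the group of automorphisms of $\widehat A$ which reduce to the identity. Let $\mathcal G^\dagger$ be the subgroup preserving $A$. For $\sigma\in\mathcal G$, gluing along $r_0$ and $\sigma r_1$ gives a lift $\fr Y_\sigma$. Every lift arises in this way.

A lift $\fr Y$ is overconvergent if and only if it is isomorphic to $\fr Y_\sigma$ for some $\sigma\in\mathcal G^\dagger$. Indeed, for such $\sigma$ the dagger affinoids glue, by (D4). Conversely, a dagger structure on $\fr Y_K$ is affinoid over each $U_i$, by Theorem \ref{thm:low}(i). By (D3), the isomorphisms $\fr Y|_{U_i}\cong\operatorname{Spf}\widehat A_i$ can then be chosen overconvergent.

\emph{Suppose that $H^1(Y,\cT)$ is finite-dimensional.} The module $\mathcal D$ of continuous derivations of $A$ is a direct summand of $A^m$, via $\partial\mapsto\partial a$. Fix a projection $\operatorname{pr}:A^m\to\mathcal D$. The map
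\[
\mathcal G\to\varpi\widehat{\mathcal D},\qquad\sigma\mapsto\operatorname{pr}(\sigma(a)-a),
\]
is bijective modulo every power of $\varpi$, and hence bijective. To see this, note that on both sides the lifts from one level to the next form a torsor under $\mathcal D/\varpi$, and the map is equivariant. Write $\xi\mapsto\sigma_\xi$ for its inverse. If $\xi\in\varpi\mathcal D$, then $\sigma_\xi(a)$ is the only solution congruent to $a$ of a system of polynomial equations over $A$. By (D3) and (D4), $\sigma_\xi\in\mathcal G^\dagger$.

Choose $\partial_1,\dots,\partial_s\in\mathcal D$ representing a basis of $H^1(Y,\cT)$, and consider $\xi=\sum t_i\partial_i$ with $t_i\in\varpi K^\circ$. Let $\fr Y$ be any lift. Suppose that an isomorphism $\fr Y\cong\fr Y_{\sigma_\xi}$ is given modulo $\varpi^l$. The obstruction to extending it lies in $H^1(Y,\cT)$, and is removed by changing the $t_i$ by multiples of $\varpi^l$. In the limit we obtain $\fr Y\cong\fr Y_{\sigma_\xi}$, with $\xi$ still a $\varpi K^\circ$-linear combination of the $\partial_i$. So $\fr Y$ is overconvergent.

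\emph{Suppose that $H^1(Y,\cT)$ is infinite-dimensional and $H^0(Y,\cT)$ is finite-dimensional.} Let $\Omega_j$ be the set of $\sigma\in\mathcal G$ such that, for every $l$, the entries of $\sigma(a)$ modulo $\varpi^l$ are polynomials in $a$ of degree at most $jl$. Then $\mathcal G^\dagger\subseteq\bigcup_{j\ge1}\Omega_j$. As $k$ is finite, each $\Omega_j$ is finite modulo each power of $\varpi$.

We choose lifts $Y_l$ over $K^\circ/\varpi^l$ inductively, starting from $Y_1=Y$. Since $H^2(Y,\cT)=0$, the extensions of $Y_l$ form a torsor under the infinite group $H^1(Y,\cT)$. The automorphism group of $Y_l$ as a lift is finite, being filtered by subgroups of $H^0(Y,\cT)$. So the extensions fall into infinitely many isomorphism classes of lifts of $Y$. Choose $Y_{l+1}$ not isomorphic to $\fr Y_\sigma \bmod\varpi^{l+1}$ for any $\sigma\in\Omega_l$. The resulting lift is not overconvergent.

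Finally, if $Y=\bP^2_k\setminus\{y\}$, then $H^0(Y,\cT)$ has dimension $8$, while $H^1(Y,\cT)=H^2_y(\bP^2,\cT)$ is infinite-dimensional.
\end{proof}

\subsection{Failure of uniqueness}

\begin{proof}[Proof of Theorem \ref{thm:low}(iii)]
Define $n_1=p$ and $n_{j+1}=n_j+p^{n_j}$, and let $\alpha=\lim n_j\in\bZ_p$. The $p$-adic expansion of $\alpha$ is not eventually periodic, so $\alpha\notin\bQ$. Put $\lambda=1+p^2$, $\kappa=\lambda^\alpha$, and
\[
g(x)=\sum_jp^jx^{n_j},\qquad h(x)=g(\lambda x)-\kappa g(x)=\sum_jp^j(\lambda^{n_j}-\kappa)x^{n_j}.
\]
The series $g$ is not overconvergent. The series $h$ is, because $|\lambda^{n_j}-\kappa|\le|p|^{n_j}$. So
\[
\gamma_0(z,x,y)=(pz,\lambda x,\kappa y),\qquad\gamma_1(z,x,y)=(pz,\lambda x,\kappa y+h(x))
\]
are automorphisms of the dagger variety $\mathbb G_m\times\bD^2$. Let $X_i^\dagger$ be its quotient by $\gamma_i^{\bZ}$. This is a $\bD^2$-bundle over the Tate curve $\mathbb G_m/p^{\bZ}$, and so is smooth, separated and quasi-compact. The rigid automorphism $\psi(z,x,y)=(z,x,y+g(x))$ satisfies $\psi\gamma_0=\gamma_1\psi$. Hence the completions $X_0$ and $X_1$ are isomorphic.

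The numbers $p,\lambda,\kappa$ are multiplicatively independent. Expanding in monomials, we find that $H^0(X_0,\cT)$ has the basis $z\partial_z$, $x\partial_x$, $y\partial_y$. These fields are overconvergent, so $\dim H^0(X_0^\dagger,\cT)=3$. On $X_1$, the field $\psi_*(y\partial_y)=(y-g(x))\partial_y$ is not overconvergent. So $\dim H^0(X_1^\dagger,\cT)\le2$.
\end{proof}

\begin{rmk}
Taking $\sigma=1$ in the proof of Theorem \ref{thm:low}(ii) shows that every non-proper smooth separated connected surface over $\Fp$ has an overconvergent lift. Lifts of proper varieties are always overconvergent. So a variety as in Theorem \ref{thm:main} has dimension at least $3$. Our example has much larger dimension, and we do not know the minimum. Nor do we know whether a smooth quasi-compact surface can have two non-isomorphic dagger structures.
\end{rmk}

\end{document}
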